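\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widehat{\mathcal{O}}_{\mathrm{vir}}}
\newcommand{\es}{\varnothing}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\title{The 3-leg vertex in K-theoretic DT theory}
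\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kononov, Okounkov and Osinenko computed the K-theoretic equivariant vertex when one of its legs is empty. We give an explicit formula for three arbitrary legs, with no restriction on the equivariant parameters. It is a sum of plethystic exponentials over the reverse plane partitions whose shape is the third leg. As an application, we identify the stable pairs vertex of $A_{r-1}\times\C$ with the vertex function of the moduli space of rank $r$ instantons.
\end{abstract}

\section{Introduction}

\subsection{}
Localization breaks the Donaldson--Thomas (DT) and Pandharipande--Thomas (PT) counts of curves in a toric threefold into contributions of edges and vertices \cite{MNOP,PT}. An edge contributes a finite product. A vertex contributes a series in the box-counting variable $q$ that depends on three partitions, its legs. We study this series in equivariant K-theory \cite{NO,Ok}.

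A change of the boundary condition at the end of a leg acts by an invertible operator on that leg, called a gauge transformation. The problem is to find a gauge in which the vertex can be written down.

\subsection{}
Kononov, Okounkov and Osinenko \cite{KOO} solved this problem for two legs: in a certain relative geometry, the vertex is one plethystic exponential. They doubted that the third leg could be included in a similarly direct way. Holmes and Schuler \cite{HS} glued their formula to compute toric strips. The vertex with one leg is a sum over reverse plane partitions, and Wuebben \cite[Theorem 1.2]{Wu} recently proved that, suitably normalized, it is symmetric under an exchange of $q$ with an equivariant variable.

For three nonempty legs, apart from the defining box count, the explicit formulas known to us describe limits of the equivariant parameters. These are the refined topological vertex \cite{IKV,NO,Arb} and its Macdonald deformation \cite{FW,KN}.

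\subsection{}
Here we solve the problem for three legs. We keep two legs in the gauge of \cite{KOO} and let the third be a fixed partition $\nu$. The vertex is then a sum over reverse plane partitions of shape $\nu$. Each term is an explicit product times the exponential of \cite{KOO}, in which two coefficients are multiplied by a tautological character and by its dual. The precise statements are Theorems \ref{t1} and \ref{t2}. For $\nu=\es$ they give the formula of \cite{KOO}, and when the first two legs are empty they give the symmetry of \cite{Wu}.

The formula is a power series in an equivariant variable, with coefficients that are exact in $q$. We do not give its counterpart with a relative condition on the third leg. The sum is infinite for $\nu\ne\es$, and Section \ref{s_nogo} shows that in no gauge can it be replaced by one exponential of the kind found in \cite{KOO}.

\subsection{}
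The formula has a natural reading in the M-theory picture of \cite{NO}. There $\C^3$ sits in a fivefold with coordinates $x,y,z,u,v$, and $q$ rotates $u$ and $v$. The right-hand side of our formula counts stable pairs on another threefold, with coordinates $u,y,v$. The leg along the $y$-axis is common to both threefolds. The other two legs leave the new threefold and become descendent insertions at its origin.

\subsection{}
The proof glues many vertices into a toric Calabi--Yau threefold whose counts are rigid in the sense of \cite{NO,Arb}. Gluing the proposed formula in the same way produces a count of quasimaps to the moduli space of instantons of large rank. That count is rigid as well, by the argument behind Okounkov's large framing vanishing \cite[Section 7.5]{Ok}. We then show that these rigidity identities have only one solution with a given limit. The idea of studying rank one through higher rank appears in \cite{Sm,AS}. The proof of Theorem \ref{t1} uses neither \cite{KOO} nor \cite{Wu}.

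\subsection{}
Section \ref{s_app} contains the applications. Every 3-leg vertex is a finite linear combination of 2-leg vertices with shifted parameters. The PT vertex of $A_{r-1}\times\C$ agrees with the vertex function of rank $r$ instantons, which is a form of the duality proposed in \cite[Section 5]{NO} and of the mirror symmetry discussed in \cite{Liu}.

\section{Definitions and the formula}

\subsection{The vertex}

\subsubsection{}
We write $x,y,z$ both for the coordinates on $\C^3$ and for their weights, which are inverse to the weights in \cite{KOO}. Put
\[
w=xz,\qquad \kappa=\sqrt{xyz},\qquad u=q/\kappa,\qquad v=1/(q\kappa),
\]
so that $xyzuv=1$. The independent variables are $x,y,\kappa,q$. Thus $w=\kappa^2/y$, and $z=w/x$ has $x$-degree $-1$. A bar inverts all variables and $\rk$ sets them to $1$.

Let $f^{(n)}$ be the result of raising all variables in $f$ to the $n$-th power and replacing each power sum $p_k$ by $p_{kn}$. Let $\Exp f=\exp\sum_n f^{(n)}/n$. For a Laurent polynomial $\sum n_aa$ without constant term, $\Exp$ means $\prod(1-a)^{-n_a}$.

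For a monomial $a$ put $\{a\}=a^{1/2}-a^{-1/2}$, and let $\{G+G'\}=\{G\}\{G'\}$. If $G$ contains neither $1$ nor $\kappa^{-2}$, then
\begin{equation}\label{bal}
\{\bar G/\kappa^2-G\}=(-\kappa)^{-\rk G}\Exp\big((1-\kappa^2)G\big).
\end{equation}
For a single monomial $G$, this tends to $-\kappa^{-1}$ as $G\to0$ and to $-\kappa$ as $G\to\infty$.

\subsubsection{}
A partition $\nu$ has character $\nu(t_1,t_2)=\sum_{(i,j)\in\nu}t_1^it_2^j$, where $i,j\ge0$ and rows run along $t_1$. In terms of arms and legs, put
\[
T^+_\nu(t_1,t_2)=\sum_{\square\in\nu}t_1^{a(\square)}t_2^{-l(\square)-1},\qquad T^-_\nu=\frac{\overline{T^+_\nu}}{t_1t_2}.
\]
The tangent space to $\Hilb(\C^2)$ at $\nu$ has character
\begin{equation}\label{tan}
T_\nu=T^+_\nu+T^-_\nu=\frac{1-I\bar I}{(1-t_1)(1-t_2)},\qquad I=1-(1-t_1)(1-t_2)\,\nu(t_1,t_2).
\end{equation}

\subsubsection{}
Let $\cI\subset\C[x,y,z]$ be a monomial ideal whose quotient has dimension at most one and character $F$. Its leg along the $y$-axis is a partition $\nu(x,z)$. Along the $x$- and $z$-axes we use $(y,w)$ as transverse coordinates, and the legs are partitions $\lambda(y,w)$ and $\mu(y,w)$. When no arguments are shown, $T_\lambda$ means $T_\lambda(y,w)$.

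With $\Pi=(1-x)(1-y)(1-z)$, the virtual tangent character is
\[
T(F)=F-\bar F/\kappa^2+F\bar F\,\Pi/\kappa^2 .
\]
We regularize it as follows:
\begin{equation}\label{Theta}
\Theta=T(F)-\frac{T_\nu(x,z)}{1-y}-\Big(\frac{xT_\lambda}{1-x}+T^+_\lambda\Big)-\Big(\frac{zT_\mu}{1-z}+T^-_\mu\Big).
\end{equation}
Let $l_k$ be the number of monomials of $x$-degree $k$ that lie neither in $\cI$ nor in the cylinder over $\nu$, and put
\[
\vol=\sum_{k>0}(l_k-|\lambda|)+\sum_{k\le0}(l_k-|\mu|).
\]
The vertex is
\[
W_\nu(\lambda,\mu)=\frac{\sum_{\cI\text{ with legs }\lambda,\mu,\nu}(-q)^{\vol}\{-\Theta\}}{\sum_{\cI\text{ with no legs}}(-q)^{\vol}\{-\Theta\}} .
\]

By \cite{KLT}, the DT vertex divided by the DT vertex with no legs is the PT vertex $\mathsf V_{\lambda\mu\nu}$. Our regularization differs from the usual one \cite{MNOP} by terms that depend only on $\lambda$ or only on $\mu$. So $W_\nu(\lambda,\mu)$ is $\mathsf V_{\lambda\mu\nu}$ times explicit half-edge factors for these two legs.

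Like the usual vertex character, $\Theta$ is a Laurent polynomial without constant term, and $\Theta=-\bar\Theta/\kappa^2$. By \eqref{bal}, each coefficient of $q$ in $W_\nu(\lambda,\mu)$ is a rational function of $x$ that is regular at $0$ and $\infty$. We expand it at $x=0$, which loses no information, and work in $\K[[x]]$ with $\K=\Q(y,\kappa)((q))$.

\subsection{Symmetric functions}

\subsubsection{}
Let $\Lambda$ be the ring of symmetric functions and $L$ its degree operator. Let $P_\lambda$ be the Macdonald polynomials with parameters $(y,w^{-1})$. We regard the vertex as an operator from $\Lambda$ to its completion,
\[
W_\nu(x)P_\mu=\sum_\lambda W_\nu(\lambda,\mu)P_\lambda .
\]
We write $\langle f|\cdot|g\rangle$ for matrix elements, where $g\in\Lambda$ and $f$ lies in the graded dual. Put
\[
c=\frac{1-uvy}{1-y}=\frac{1-w^{-1}}{1-y},\qquad \eta=(1-u)(1-v).
\]
Let $\Gamma_+(f)$ be multiplication by $\Exp\big(cfp_1/(v-1)\big)$, and let $\Gamma_-(f)$ be the translation $p_n\mapsto p_n+\big(f/(1-u)\big)^{(n)}$. Then
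\begin{equation}\label{comm}
\Gamma_-(f)\Gamma_+(g)=\Exp(-cfg/\eta)\,\Gamma_+(g)\Gamma_-(f),\qquad a^{-L}\Gamma_\pm(f)a^L=\Gamma_\pm(a^{\mp1}f).
\end{equation}

\subsubsection{}
The Hall product identifies operators with their kernels, which are symmetric functions in two alphabets $p,p'$. The kernel of $\Gamma_+(f)\Gamma_-(g)$ is
\begin{equation}\label{kernel}
\Exp\Big(\frac{cf}{v-1}\,p_1+\frac{g}{1-u}\,p'_1+p_1p'_1\Big).
\end{equation}

\begin{lem}\label{l_gauss}
Let $B_1,B_2$ be linear operators on $\Lambda$ that preserve the degree and fix $1$. Suppose that
\[
(B_1\otimes B_2)\Exp(a_1p_1+a_2p'_1+a_3p_1p_1')=\Exp(b_1p_1+b_2p'_1+b_3p_1p_1')
\]
with all $a_i,b_i$ nonzero. Then $B_i$ is the ring automorphism $p_n\mapsto(b_i/a_i)^{(n)}p_n$.
\end{lem}

\begin{proof}
As an operator, each exponential is a product of three factors: a unitriangular one that raises the degree, an invertible one that preserves it, and a unitriangular one that lowers it. Truncating to degrees at most $d$ shows that $B_1$ and $B_2$ are invertible. Such a factorization is unique, so $B_1$ conjugates multiplication by $\Exp(a_1p_1)$ into multiplication by $\Exp(b_1p_1)$. The homogeneous components of $\Exp(a_1p_1)$ generate $\Lambda$, which determines $B_1$. The same argument applies to $B_2$.
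\end{proof}

\subsection{Reverse plane partitions}

\subsubsection{}
A reverse plane partition of shape $\nu$ is a function $\pi\colon\nu\to\Z_{\ge0}$ that weakly increases along rows and columns. Its size $|\pi|$ is the sum of its values. Define
\begin{gather*}
V_\pi=\sum_{(i,j)\in\nu}u^iv^jy^{-\pi(i,j)},\qquad I_\pi=1-\eta V_\pi,\\
N_\pi=\frac{V_\pi-V_\nu+(u^{-1}-1)(V_\pi\bar V_\pi-V_\nu\bar V_\nu)}{1-y},\qquad M_\pi=\Exp\big((1-uvy)N_\pi\big),
\end{gather*}
where the subscript $\nu$ refers to $\pi=0$. The Laurent polynomial $N_\pi$ has rank $|\pi|$. Since $\pi$ is monotone, $N_\pi$ contains neither $1$ nor $(uvy)^{-1}$. So $M_\pi$ is a finite product. We also put
\[
\Omega_\nu(x)=\Exp\Big(\frac{1-uvy}{1-y}\,T^+_\nu(u,v)-\frac{1-xyz}{1-y}\,T^+_\nu(x,z)\Big).
\]
The first term in the argument has positive order in $q$, and the second has positive order in $x$.

The torus-fixed stable pairs with one leg $\nu$ are indexed by reverse plane partitions \cite{PT}. By \eqref{bal}, the 1-leg vertex $W_\nu(\es,\es)$ is obtained from $\sum_\pi x^{|\pi|}M_\pi$ by exchanging $(x,z)$ with $(u,v)$.

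\subsubsection{Example}\label{s_box}
For $\nu=\square$, the function $\pi$ is an integer $d\ge0$, and $N_\pi=y^{-1}+\dots+y^{-d}$. The $q$-binomial theorem gives
\begin{equation}\label{qbin}
\sum_\pi x^{|\pi|}M_\pi=\Exp\Big(\frac{1-xyz}{1-y}\,\frac1z\Big).
\end{equation}
Exchanging the variables, we get $W_\square(\es,\es)=\Exp(c/v)=\Omega_\square\sum_\pi x^{|\pi|}M_\pi$.

\subsection{Main result}

\subsubsection{}

\begin{thm}\label{t1}
There is a unique invertible operator $\Psi(x)$ on $\Lambda$, preserving the degree and fixing $1$, such that for every partition $\nu$
\begin{equation}\label{main}
\Psi(x)\,W_\nu(x)\,\Psi(x/w)^{-1}=\Omega_\nu(x)\sum_\pi x^{|\pi|}M_\pi\,\Gamma_+(\bar I_\pi)\,\Gamma_-(I_\pi).
\end{equation}
The sum is over reverse plane partitions of shape $\nu$.
\end{thm}

The gauge transformation $\Psi$ is built from 2-leg vertices in Section \ref{s_gauge}, and its coefficients of $q$ are rational in $x$. Its uniqueness follows from the case $\nu=\es$ and Lemma \ref{l_gauss}.

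\subsubsection{}
The operator $\Psi$ disappears in the relative geometry of \cite{KOO}. Let $S$ be the blow-up of $\bP^1\times\C$ at a fixed point, and let $X=S\times\C$. Our $\C^3$ is the chart of $X$ at the node of the reducible fiber $C_1\cup C_2\subset S$. The curve $C_1$ is the $x$-axis and $C_2$ is the $z$-axis. They end on two divisors $D_1,D_2\cong\C^2$.

Let $Z_\nu$ be the K-theoretic count of stable pairs on $X$, relative to $D_1\sqcup D_2$, that have the leg $\nu$ along the $y$-axis. It is defined by localization, with the cylinder over $\nu$ subtracted from the tangent character and from the Euler characteristic. We use the twisted virtual structure sheaf of \cite{KOO}, and its identification of $K(\Hilb D_1)$ and $K(\Hilb D_2)$ with symmetric functions in $p$ and $p'$. In our weights, \cite[Theorem 1]{KOO} says that
\begin{gather*}
Z_\es=\Exp(\mathsf Ap_1+\mathsf Ap_1'+\mathsf Bp_1p_1'),\\
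\mathsf A=\frac{q}{\{y\}(1-q\kappa)},\qquad \mathsf B=-\frac{q}{\{y\}\{xz\}}\,\frac{1-q/\kappa}{1-q\kappa}.
\end{gather*}

\begin{thm}\label{t2}
For every $\nu$,
\[
Z_\nu=\Omega_\nu\sum_\pi x^{|\pi|}M_\pi\,\Exp\big(\mathsf A\,\bar I_\pi\,p_1+\mathsf A\,I_\pi\,p_1'+\mathsf B\,p_1p_1'\big).
\]
\end{thm}

\begin{proof}
By localization, $Z_\nu$ is obtained from the kernel of $W_\nu$ by applying a degree-preserving operator in each alphabet. These two operators collect the contributions of the edges $C_i$ and of the bubbles at $D_i$. They fix $1$ and do not depend on $\nu$.

By Theorem \ref{t1}, $Z_\nu$ is therefore obtained from the kernel of the right-hand side of \eqref{main} by an operator $B_1\otimes B_2$ of the same kind. The case $\nu=\es$ and Lemma \ref{l_gauss} show that $B_1$ and $B_2$ rescale the power sums. Now apply these rescalings to \eqref{kernel}.
\end{proof}

\subsubsection{Example}
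Let $\nu=\square$, and let $\langle\,\cdot\,\rangle$ be the average with weights $x^{|\pi|}M_\pi$. By \eqref{qbin},
\begin{equation}\label{moments}
\langle V_\pi^k\rangle=\Exp\Big(\frac{y^{-k}-1}{1-y}\,(z^{-1}-xy)\Big),\qquad k\in\Z .
\end{equation}
In degree one $\Psi$ is a scalar, and it cancels from the following ratio:
\begin{align*}
\frac{\mathsf V_{\square\square\square}}{\mathsf V_{\square\es\es}\mathsf V_{\es\square\es}\mathsf V_{\es\es\square}}
&=\langle I_\pi\bar I_\pi\rangle-\frac\eta c\\
&=1+\kappa^2\eta^2-\eta\Big(\frac{1-x}{1-1/(yz)}+\frac{1-y}{1-1/(xz)}+\frac{1-z}{1-1/(xy)}\Big).
\end{align*}
The result is symmetric in $x,y,z$, as it must be, although \eqref{main} treats the three axes differently. At $\kappa=1$ it becomes $q^2-q+1-q^{-1}+q^{-2}$, the value given by the topological vertex.

\section{Proof of Theorem \ref{t1}}

\subsection{The limit $x\to0$}

\subsubsection{}
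We first prove \eqref{main} at $x=0$. Kimura and Noshita \cite[Section 3.6]{KN} identified this limit with the Macdonald vertex of Foda and Wu \cite{FW}. We need its exact normalization, so we give a proof, using the diagonal slices of \cite{ORV}.

\begin{prop}\label{p_lim}
$W_\nu(0)=\Exp\big(c\,T^+_\nu(u,v)\big)\,\Gamma_+(\bar I_\nu)\,\Gamma_-(I_\nu)$.
\end{prop}

Let $m_k=x^iz^j$ be the smallest monomial with $i-j=k$ and $(i,j)\notin\nu$. The part of $\cI$ of $x$-degree $k$ is $m_k$ times the ideal of a partition $\lambda^k$ in $\C[y,w]$. We have $|\lambda^k|=l_k$, with $\lambda^k=\lambda$ for $k\gg0$ and $\lambda^k=\mu$ for $k\ll0$.

The passage from $k$ to $k+1$ is either an \emph{$x$-step}, $m_{k+1}=xm_k$, or a \emph{$z$-step}, $m_{k+1}=m_k/z$. Put $(\alpha,\beta)=(\lambda^k,\lambda^{k+1})$ for an $x$-step and $(\alpha,\beta)=(\lambda^{k+1},\lambda^k)$ for a $z$-step. Then $\cI$ is an ideal exactly when $\alpha/\beta$ is a horizontal strip at every step.

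Let $\Theta_0$ and $\Theta_+$ be the parts of $\Theta$ of zero and of positive $x$-degree. By \eqref{bal},
\[
\lim_{x\to0}\{-\Theta\}=(-\kappa)^{-\rk\Theta_+}\{-\Theta_0\}.
\]

\subsubsection{}
We compute $\Theta_0$. Put $R_\alpha=\sum_{i\ge1}w^{i-1}y^{\alpha_i}$ and $R_k=R_{\lambda^k}$. Then
\[
\ch\cI=\sum_k\frac{m_kR_k}{1-y},\qquad T(F)=\frac1\Pi-\overline{\Pi\ch\cI}\cdot\ch\cI .
\]
Let $e_k$ be $1$ if $k\to k+1$ is an $x$-step and $0$ otherwise, and let $\epsilon_k=e_k-e_{k-1}$. The part of $\Pi\ch\cI$ of $x$-degree $k$ is
\[
m_k\big[w^{1-e_{k-1}}(R_k-R_{k-1})+w^{e_k}(R_k-R_{k+1})+\epsilon_k(1-w)R_k\big].
\]
By \eqref{tan}, $(1-\bar w)\bar R_\alpha R_\alpha/(1-y)=1/((1-y)(1-w))-T_\alpha$.

Expand \eqref{Theta} in powers of $x$ and $z$, and group the terms of $x$-degree zero by steps. We get
\[
\Theta_0=\sum_{\text{steps}}G_{\alpha\beta}+\sum_k\epsilon_kT_{\lambda^k}-T^+_\lambda-T^-_\mu,\qquad
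G_{\alpha\beta}=\frac{(\bar R_\alpha-\bar R_\beta)(R_\beta-R_\alpha/w)}{1-y}.
\]
Summation by parts, applied separately to $T^+$ and $T^-$, gives
\begin{equation}\label{Theta0}
\Theta_0=\sum_{x\text{-steps}}(G_{\alpha\beta}+T^+_\alpha-T^+_\beta)+\sum_{z\text{-steps}}(G_{\alpha\beta}+T^-_\alpha-T^-_\beta).
\end{equation}

\subsubsection{}
Fix a step. Put $a_i=w^{i-1}y^{\alpha_i}$ and $b_i=w^{i-1}y^{\beta_i}$, and let $h$ exceed the length of $\alpha$. The polynomial
\[
H=\frac1{1-y}\sum_{i\le j<h}(a_i-b_i)\Big(\frac1{wb_j}-\frac1{a_{j+1}}\Big)
\]
has rank $0$, and its monomials have the form $y^sw^{-t}$ with $s\ge0$, $t>0$. Macdonald's product formula for the Pieri coefficients \cite[VI.6, Example 2]{Mac} reads
\[
\psi_{\alpha/\beta}=\Exp\big((1-\kappa^2)H\big),\qquad
\varphi_{\alpha/\beta}=\psi_{\alpha/\beta}\Exp\big((1-\kappa^2)(T^+_\beta-T^+_\alpha)\big).
\]
Directly from the definitions,
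\begin{align*}
(1-y)(G_{\alpha\beta}+\bar H/\kappa^2)&=\sum_{j<h}\Big(\frac1{a_j}-\frac1{b_j}\Big)\Big(\sum_{i<j}b_i-\frac1w\sum_{i\le j}a_i\Big),\\
(1-y)\,T^+_\alpha&=\sum_{i\le j<h}\Big(\frac{a_i}{wa_j}-\frac{a_i}{a_{j+1}}\Big).
\end{align*}
Add these, subtract the second identity for $\beta$, and use $a_h=b_h$. The result is
\[
G_{\alpha\beta}+T^+_\alpha-T^+_\beta=H-\bar H/\kappa^2 .
\]
Put $d=|\alpha|-|\beta|$. By \eqref{bal} and \eqref{Theta0}, an $x$-step contributes $\psi_{\alpha/\beta}$ to $\{-\Theta_0\}$, and a $z$-step contributes $(-\kappa)^d\varphi_{\alpha/\beta}$.

\subsubsection{}
To find $\rk\Theta_+$, write $F=\nu(x,z)/(1-y)+F'$ and $I=1-(1-x)(1-z)\nu(x,z)$. Then
\[
T(F)-\frac{T_\nu(x,z)}{1-y}=F'\bar I-\bar F'I/\kappa^2+F'\bar F'\,\Pi/\kappa^2 .
\]
Set $y=w=1$ and $\Delta_k=l_{k+1}-l_k$. The last term vanishes, $I$ becomes $\sum_s\epsilon_sx^s$, and $F'$ becomes $\sum_k\Delta_kx^{k+1}/(1-x)$. Since $\sum\Delta_k=|\lambda|-|\mu|$ and $\sum\epsilon_s=1$,
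\[
\Theta\big|_{y=w=1}=\sum_{k,s}\Delta_k\,\epsilon_s\,\frac{x^{k+1-s}+x^{s-k}-1-x}{1-x}.
\]
The positive part of the fraction has rank $\frac12-|k+\frac12-s|$. If $m_k=x^iz^j$, put $|m_k|=i+j$. Then $\sum_s\epsilon_s|k-s|=|m_k|$, because both sides have the same second differences and equal $k$ for $k\gg0$. Therefore
\[
\rk\Theta_+=-\sum_k\Delta_k\min(|m_k|,|m_{k+1}|),\qquad\text{while}\qquad \vol=-\sum_kk\,\Delta_k .
\]

\subsubsection{}
For a step that starts at $m_k=x^iz^j$, put $\zeta=u^iv^j$. Collecting all factors, an $x$-step has weight $\zeta^d\psi_{\alpha/\beta}$ and a $z$-step has weight $\zeta^{-d}\varphi_{\alpha/\beta}$. By the branching and Pieri rules \cite[VI.6, VI.7]{Mac}, these are the matrix elements in the basis $P_\alpha$ of the translation $p_n\mapsto p_n+\zeta^n$ and of multiplication by $\Exp(cp_1/\zeta)$. The numerator of $W_\nu(0)$ is the composition of these operators in the order of increasing $k$. We have
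\[
\sum_{x\text{-steps}}\zeta=\frac{I_\nu}{1-u},\qquad \sum_{z\text{-steps}}\zeta^{-1}=\frac{\bar I_\nu}{v-1}.
\]

Move all translations to the right. This produces a factor $\Exp(c\zeta/\zeta')$ for each $x$-step $\zeta$ that comes after a $z$-step $\zeta'$. The pairs in the opposite order correspond to the boxes of $\nu$, and their ratios $\zeta/\zeta'$ add up to $T^-_\nu(u,v)$. So the numerator equals
\[
\Exp\big(-cI_\nu\bar I_\nu/\eta-c\,T^-_\nu(u,v)\big)\,\Gamma_+(\bar I_\nu)\Gamma_-(I_\nu).
\]
In particular the denominator is $\Exp(-c/\eta)$. Proposition \ref{p_lim} now follows from \eqref{tan}. \qed

\subsection{Rigidity and the gauge}

\subsubsection{}
A regular unimodular triangulation of a convex lattice polygon defines a toric Calabi--Yau threefold $Y$. We choose coordinates on its torus so that varying $x$, at fixed $y$ and $\kappa$, is the action of the one-parameter subgroup given by the horizontal lattice vector. The next lemma is an instance of the rigidity principle of \cite[Section 7]{NO} and \cite[Section 3]{Arb}.

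\begin{lem}\label{l_rigid}
If only horizontal sides of the polygon have interior lattice points, then the PT partition function $\sum(-q)^nQ^\beta\chi(\mathrm{PT}(Y,\beta,n),\tO)$ does not depend on $x$.
\end{lem}

\begin{proof}
The virtual canonical bundle has a square root that is equivariant for a cover of the torus \cite[Section 6]{NO}. So $\tO$ is a genuine equivariant class.

The threefold $Y$ is projective over an affine toric variety. Every compact irreducible curve in $Y$ is contracted either to the fixed point or to a point of a one-dimensional orbit that corresponds to a horizontal side. The weights of these orbits do not involve $x$. Suppose that an element $g$ of the torus acts on them with infinite order. Then every $g$-fixed pair is supported in the compact fiber over the fixed point. The $g$-fixed locus is thus proper, and by localization the Euler characteristic is regular at $g$.

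Hence for generic $y,\kappa$ each coefficient of the partition function has no poles for $x\in\C^\times$. It is glued from vertices and edges \cite{MNOP,KLT}, so by \eqref{bal} it is bounded at $x=0,\infty$. It is therefore constant in $x$.
\end{proof}

\subsubsection{}
We call the row of triangles between two consecutive horizontal lattice lines a \emph{strip}. Its charts, from left to right, have coordinates $x_j,z_j$ with $z_j=1/x_{j+1}$, and a third coordinate of $x$-degree zero. There are two kinds of triangles.

If the horizontal edge is on the lower line, the third coordinate is $y$ and $x_jz_j=w$. The chart contributes $W_\nu(x_j)$.

If the horizontal edge is on the upper line, the third coordinate is $w$ and $x_jz_j=y$. We use such charts only with an empty third leg. They contribute an operator $W^*(x_j)$, defined by the same formulas as $W_\es$ and with the same $T^\pm_\lambda(y,w)$. Exchanging $y$ and $w$ exchanges $T^+$ and $T^-$. Hence $W^*$ is conjugate to $W_\es|_{y\leftrightarrow w}$ by a degree-preserving operator that does not depend on $x$.

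Our regularization makes the edges inside a strip trivial. Indeed, the two bracketed terms of \eqref{Theta} cancel along such an edge, since
\[
\frac{zT_\mu}{1-z}+T^-_\mu+\frac{z^{-1}T_\mu}{1-z^{-1}}+T^+_\mu=0 .
\]
Also, by the \v Cech computation in each $x$-degree, the numbers $\vol$ add up to the Euler characteristic of the curve less that of its cylinders along the third legs. So a strip contributes the product of its vertex operators, with $Q^L$ inserted for an edge with K\"ahler variable $Q$.

\subsubsection{}\label{s_gauge}
For $\ell\ge1$, consider the vector and the covector
\begin{align*}
|\ell,x\rangle&=W^*(x)\,Q_1^L\,W^*(x/y)\cdots Q_{\ell-1}^L\,W^*(x/y^{\ell-1})\,|1\rangle,\\
\langle\ell,x|&=\langle1|\,W^*(xy^\ell)\,Q'^{\,L}_{\ell-1}\cdots W^*(xy^2)\,Q'^{\,L}_1\,W^*(xy).
\end{align*}
By Proposition \ref{p_lim} and \eqref{comm}, up to a fixed change of basis and an invertible scalar series, $|\ell,0\rangle$ equals
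\[
\Exp\big(c^*p_1(1+Q_1+Q_1Q_2+\dots+Q_1\cdots Q_{\ell-1})\big),\qquad c^*\neq0 .
\]
Its coefficients in the $Q_i$ span the degree $d$ part of $\Lambda$ for every $d\le\ell$. The same holds for $\langle\ell,0|$ and the dual space.

The pairing $\langle\ell,x|Q^L|\ell',x\rangle$ is the partition function of a triangle of height one. By Lemma \ref{l_rigid} it equals $\langle\ell,0|Q^L|\ell',0\rangle$. In each degree $d$, the matrix of pairings between the coefficients therefore has rank equal to the number of partitions of $d$. It follows that the coefficients of the $|\ell,x\rangle$ span as well, and that they satisfy the same linear relations as those of the $|\ell,0\rangle$. So there is a unique invertible degree-preserving operator $\Psi(x)$ with
\begin{equation}\label{Psi}
|\ell,x\rangle=\Psi(x)^{-1}|\ell,0\rangle,\qquad \langle\ell,x|=\langle\ell,0|\,\Psi(x)
\end{equation}
for all $\ell$. By \eqref{Psi}, both $\Psi$ and $\Psi^{-1}$ are regular at $x=0$, with $\Psi(0)=1$ and $\Psi(x)1=1$.

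Next apply Lemma \ref{l_rigid} to the trapezoid with partition function
\[
\langle\ell,x|\,Q^LW_\es(x)Q'^{\,L}\,|\ell,x/w\rangle .
\]
By \eqref{Psi} and the spanning property,
\begin{equation}\label{2leg}
\Psi(x)W_\es(x)\Psi(x/w)^{-1}=W_\es(0)=\Gamma_+(1)\Gamma_-(1).
\end{equation}
This is Theorem \ref{t1} for $\nu=\es$.

\subsection{A gluing identity}

\subsubsection{}
We must show that the two families
\begin{align*}
U_\nu(x)&=\Omega_\nu(x)^{-1}\,\Psi(x)W_\nu(x)\Psi(x/w)^{-1},\\
U^\circ_\nu(x)&=\sum_\pi x^{|\pi|}M_\pi\,\Gamma_+(\bar I_\pi)\Gamma_-(I_\pi)
\end{align*}
coincide. They agree at $x=0$ by Proposition \ref{p_lim}. We now show that they satisfy the same identities.

A tilde denotes the substitution $y\mapsto1/y$ at fixed $x,\kappa,q$, so that $\tilde w=wy^2$. Put $\sd_\nu=\det V_\nu=\prod_{(i,j)\in\nu}u^iv^j$ and
\[
\se_m(\nu)=(-\kappa)^{(1-m)|\nu|}\,\sd_\nu^{\,m-1}\,\{-T_\nu(u,v)\}.
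\]
Fix integers $m$, $\ell\ge1$ and $\rho>\ell+|m|$, and let $r=2\rho+1$. Introduce variables $a_k$ for $-\rho\le k\le\rho$. Put $Q_k=a_k/a_{k+1}$, put $Q_{kl}=Q_{lk}=a_k/a_l$ for $k<l$, and put
\begin{equation}\label{qk}
\fq_k=a_k^{m-1}\prod_{l\ne k}Q_{kl},\qquad\text{so that}\qquad \fq_{k+1}/\fq_k=Q_k^{2k+2-m}.
\end{equation}
Let $x_k=xw^{-k}$ and $x'_k=xy^m\tilde w^{-k}=x_ky^{m-2k}$. For covectors $f,f'$ and vectors $g,g'$ of degree at most $\ell$, define the Laurent series in the $Q_k$
\begin{multline*}
\mathcal Z_n(U)=\sum_{\sum|\nu_k|=n}\ \prod_k\fq_k^{|\nu_k|}\,\se_{m-2k}(\nu_k)\\
\times\Big\langle f\Big|\prod_ka_k^{-L}U_{\nu_k}(x_k)a_k^L\Big|g\Big\rangle\,
\Big\langle f'\Big|\prod_ka_k^{-L}\tilde U_{\nu_k}(x'_k)a_k^L\Big|g'\Big\rangle,
\end{multline*}
where $k$ increases from left to right in the operator products.

\begin{prop}\label{p_glue}
Both $\mathcal Z_n(U)$ and $\mathcal Z_n(U^\circ)$ are independent of $x$.
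\end{prop}

\subsubsection{}
We begin with $U$. Take the polygon whose lattice points are
\[
(i,1),\ |i|\le\ell;\qquad (i,0),\ -\rho\le i\le\rho+1;\qquad (i,-1),\ |i-m|\le\ell .
\]
Join $(0,1)$ and $(m,-1)$ to all points of the middle row. Join every other point of the outer rows to the end of the middle row on its side. This is a regular triangulation made of two strips. Since $\rho>\ell+|m|$, the polygon is strictly convex at both ends of the middle row, and Lemma \ref{l_rigid} applies.

The segment from $(k,0)$ to $(k+1,0)$ corresponds to a curve $\Sigma_k$. It joins a chart of the upper strip, with first coordinate $x_k$, to a chart of the lower strip, with first coordinate $x'_k$. The lower strip is described by the operators with a tilde.

The curves $\Sigma_k$ and $\Sigma_{k+1}$ are disjoint sections of a ruled surface, in which $\Sigma_k^2=m-2k-2$. These surfaces give all relations among the classes of compact toric curves. By \eqref{qk}, we may therefore give the K\"ahler weight $Q_k$ to the fibers of the surface, and the weight $\fq_k$, times a variable recording $n$, to $\Sigma_k$. The remaining $4\ell$ curves get independent weights.

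\subsubsection{}
Consider an edge with partition $\nu$ that joins charts $(x,z,y)$ and $(x',z',1/y)$, where $x'=xy^m$ and $z'=zy^{2-m}$. Its contribution is $(-q)^\chi\{\bar G/\kappa^2-G\}$, where
\[
G=\frac{T^+_\nu(x,z)}{1-y}+\frac{T^+_\nu(x',z')}{1-1/y}.
\]
Write $\sd_\nu=u^{s_1}v^{s_2}$. Then
\[
\chi=|\nu|+ms_1+(2-m)s_2,\qquad \rk G=(m-1)|\nu|+ms_1-(2-m)s_2 .
\]
By \eqref{bal}, the edge cancels the part of $\Omega_\nu(x)\tilde\Omega_\nu(x')$ that depends on $x$. Since $c+\tilde c=1+uv$, the product of the edge and these two prefactors is
\[
(-q)^\chi(-\kappa)^{-\rk G}\Exp\big((1+uv)T^+_\nu(u,v)\big)=\se_m(\nu).
\]
For the last equality, use $\det T^+_\nu(u,v)=u^{s_1}v^{-s_2-|\nu|}$ and
\[
\Exp\big((1+uv)T^+_\nu\big)=(-\kappa)^{|\nu|}\,(\det T^+_\nu)^{-1}\,\{-T_\nu\}.
\]

Now substitute $W_\nu=\Omega_\nu\Psi^{-1}U_\nu\Psi$ into the partition function of the polygon. The operators $\Psi$ cancel between neighbors, since $x_{k+1}=x_k/w$. By \eqref{Psi}, at the ends of each strip they turn the probes into $\langle\ell,0|$ and $|\ell,0\rangle$. The coefficients of these probes span all degrees up to $\ell$. So Lemma \ref{l_rigid} proves the claim for $U$.

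\subsubsection{}\label{s_wick}
We turn to $U^\circ$. For reverse plane partitions $\pi_k$ of shapes $\nu_k$, put
\[
\sa=\sum_k a_k,\qquad V=\sum_k a_kV_{\pi_k},\qquad E_{kl}=\frac{1-I_{\pi_k}\bar I_{\pi_l}}{\eta}.
\]
By \eqref{comm},
\begin{equation}\label{wick}
\prod_k\Gamma_+(\bar I_{\pi_k}/a_k)\,\Gamma_-(a_kI_{\pi_k})=\fv\,\Exp\Big(c\sum_{k<l}Q_{kl}E_{kl}\Big)\,\Gamma_+(\overline{\sa-\eta V})\,\Gamma_-(\sa-\eta V),
\end{equation}
where $\fv=\Exp(-c\sum_{k<l}Q_{kl}/\eta)$. The matrix element of the last two factors between $f$ and $g$ is a symmetric Laurent polynomial $\tau(V)$ in the $n$ monomials of $V$. Its exponents lie in $[-\ell,\ell]$.

Let $\mathcal M(r,n)$ be the moduli space of framed torsion-free sheaves of rank $r$ and charge $n$ on the plane, with plane weights $u,v$ and framing weights $a_k$. In terms of the tautological bundle $V$, its tangent bundle is
\[
\cT(V)=\cP(V)+\overline{\cP(V)}/(uv),\qquad \cP(V)=V\bar\sa+(u^{-1}-1)V\bar V .
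\]
For the character $V$ above, $\cT(V)=\sum_{k,l}(a_k/a_l)E_{kl}$.

Let $\mathrm{QM}_d$ be the space of degree $d$ quasimaps from $\bP^1$ to $\mathcal M(r,n)$, with $y$ acting on $\bP^1$. We use the following standard facts \cite{CKM}, \cite[Sections 4.3 and 7]{Ok}.
\begin{itemize}
\item The space $\mathrm{QM}_d$ is proper over the affine quiver variety, where the $(u,v)$-torus has a single fixed point.
\item Its torus-fixed points are isolated. They are indexed by pairs $\pi_k,\pi'_k$ of reverse plane partitions of a common shape $\nu_k$, with $\sum|\nu_k|=n$ and $\sum(|\pi_k|+|\pi'_k|)=d$.
\item At a fixed point the tautological bundle has fibers $V_0=\sum a_kV_{\pi_k}$ and $V_\infty=\sum a_k\tilde V_{\pi'_k}$. The point contributes $\{-T^{\rm vir}\}$ to $\chi(\mathrm{QM}_d,\tO)$, where
\[
T^{\rm vir}=\frac{\cT(V_0)}{1-y}+\frac{\cT(V_\infty)}{1-1/y}.
\]
\end{itemize}

\subsubsection{}
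Write $n_k=|\nu_k|$. By \eqref{bal} with $uvy$ in place of $\kappa^2$, the term $(k,k)$ of $T^{\rm vir}$ contributes
\[
\{-T_{\nu_k}(u,v)\}\,(-\sqrt{uvy})^{-|\pi_k|}M_{\pi_k}\,(-\sqrt{uv/y})^{-|\pi'_k|}\tilde M_{\pi'_k}.
\]
For $k<l$, let $E=E_{kl}$, let $E'$ be its analogue at $\infty$, and put
\[
H=\frac{E}{1-y}+\frac{E'}{1-1/y},\qquad H'=H-E-E'.
\]
The terms $(k,l)$ and $(l,k)$ of $T^{\rm vir}$ add up to $Q_{kl}H-\overline{Q_{kl}H'}/(uv)$. We have $H-uvH'=cE+\tilde cE'$, and
\begin{gather*}
\rk E=n_k+n_l,\qquad \rk H=n_k+n_l+|\pi_k|+|\pi'_k|-|\pi_l|-|\pi'_l|,\\
\det E=(uv)^{-n_l}\det V_{\pi_k}/\det V_{\pi_l}.
\end{gather*}
Using $\{a\}=-a^{-1/2}(1-a)$, we find that these two terms contribute
\begin{gather*}
(-Q_{kl})^{n_k+n_l}\,\frac{\xi_k}{\xi_l}\,\Exp\big(Q_{kl}(cE+\tilde cE')\big),\\
\xi_k=(uv)^{n_k/2}\,\sd_{\nu_k}\,(-\sqrt{uvy})^{-|\pi_k|}(-\sqrt{uv/y})^{-|\pi'_k|}.
\end{gather*}

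Now $\prod_{k<l}\xi_k/\xi_l=\prod_k\xi_k^{-2k}$. Since $uvy=1/w$, $uv/y=1/\tilde w$ and $uv=\kappa^{-2}$, this factor produces exactly the dependence of $x_k$, $x'_k$ and $\se_{m-2k}$ on $k$. Comparing with \eqref{wick} term by term, we obtain
\begin{multline}\label{qm}
\mathcal Z_n(U^\circ)=\fv\tilde\fv\,(-\kappa)^{(1-m)n}\sum_{d\ge0}(-x\sqrt{uvy})^d\\
\times\chi\big(\mathrm{QM}_d,\ \tO\otimes(\det V_\infty)^{m-1}\,\tau(V_0)\,\tau'(V_\infty)\big),
\end{multline}
where $\tau'$ is the polynomial attached to $f',g'$.

\subsubsection{}
It remains to show that the terms of \eqref{qm} with $d>0$ vanish. By linearity, we may take $\tau,\tau'$ to be monomial symmetric functions with exponents in $[-\ell,\ell]$. By properness, the Euler characteristic is then a Laurent polynomial in $y^{1/2}$. Write
\[
T^{\rm vir}=\cP(V_0)+\cP(V_\infty)+G-\frac{\bar G}{uv},\qquad G=\frac{y\,\cP(V_0)}{1-y}+\frac{y^{-1}\cP(V_\infty)}{1-1/y}.
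\]

Let $y\to0$ or $y\to\infty$, and put $t=\min(|y|,|y|^{-1})$. In $G-\bar G/(uv)$ and in the terms $(u^{-1}-1)V\bar V$, the weights that involve $y$ occur in pairs whose contributions stay bounded. The terms $V_0\bar\sa$ and $V_\infty\bar\sa$ contribute $O(t^{rd/2})$. The insertions contribute $O(t^{-(\ell+|m-1|)d})$.

Since $r/2>\ell+|m-1|$, for $d>0$ the Laurent polynomial tends to $0$ at both ends, so it is zero. This proves Proposition \ref{p_glue}. \qed

\subsection{Conclusion of the proof}

\subsubsection{}
We prove $U_\nu=U^\circ_\nu$ by induction on $n=|\nu|$, starting from \eqref{2leg}. Let $n\ge1$, and write
\[
U_\nu=\Gamma_+(1)\,\fu_\nu\,\Gamma_-(1),\qquad U^\circ_\nu=\Gamma_+(1)\,\fu^\circ_\nu\,\Gamma_-(1).
\]
For a pair $\Phi=(f,g)$ of a homogeneous covector and a homogeneous vector, put $\Phi(\fu)=\langle f|\fu|g\rangle$, and call $\deg g-\deg f$ the \emph{charge} of $\Phi$. We also allow linear combinations of pairs of the same charge.

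\begin{lem}\label{l_one}
Let $\Phi,\Phi'$ have charges $j,j'$, and suppose that $|j+j'+n(m-1)|<n$. Then
\[
\sum_{|\nu|=n}\se_m(\nu)\,\Phi\big(\fu_\nu(x)\big)\,\Phi'\big(\tilde\fu_\nu(xy^m)\big)
\]
does not change when $\fu$ is replaced by $\fu^\circ$.
\end{lem}

\begin{proof}
Choose $\ell$ to bound the degrees, and choose $\rho>\ell+|m|$. The difference $\mathcal Z_n(U)-\mathcal Z_n(U^\circ)$ is independent of $x$ and vanishes at $x=0$, so it is zero. By the induction hypothesis, only the terms with a single nonempty $\nu_k$ survive in it.

In such a term the factors with $l\neq k$ are $\Gamma_+(1/a_l)\Gamma_-(a_l)$. Move all $\Gamma_+$ to the left and all $\Gamma_-$ to the right. The first operator product becomes
\[
\fv\cdot\Gamma_+(\bar\sa)\;a_k^{-L}\big(\fu_{\nu_k}(x_k)+O(Q)\big)a_k^L\;\Gamma_-(\sa).
\]
Here $O(Q)$ is a power series in the $Q_i$ without constant term. It arises from commuting $\fu_{\nu_k}$ with $\Gamma_-(\sum_{l<k}a_l/a_k)$ and $\Gamma_+(\sum_{l>k}a_k/a_l)$. The second product has the same form.

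The outer factors do not depend on $k$, and they act invertibly on covectors and vectors of degree at most $\ell$. So we may drop them. The $k$-th term is then the monomial $\fq_k^na_k^{j+j'}$ times a power series in the $Q_i$. By \eqref{qk}, the ratio of the monomials for $k+1$ and $k$ is
\[
Q_k^{\,n(2k+2-m)-j-j'}.
\]
By hypothesis, the exponent is positive for $k\ge0$ and negative for $k<0$. Thus the monomial for $k=0$ strictly divides all the others, and its coefficient must vanish. This is the claim.
\end{proof}

\subsubsection{}
We have $\Phi(\fu_\nu(0))=\tau_\Phi(V_\nu)$, where
\begin{equation}\label{tau}
\tau_\Phi(V)=\langle f|\,\Gamma_+(-\bar\eta\bar V)\,\Gamma_-(-\eta V)\,|g\rangle .
\end{equation}
Let $\mathbf t(\Phi)$ be the vector with entries $\tau_\Phi(V_\nu)$, $|\nu|=n$.

\begin{lem}\label{l_span}
For every $j$, the vectors $\mathbf t(\Phi)$ with $\Phi$ of charge $j$ span the space of all $\K$-valued functions on partitions of $n$.
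\end{lem}

\begin{proof}
If $f$ is dual to $p_\alpha$ and $g=p_\beta$, then $\tau_\Phi$ is a nonzero multiple of $p_\alpha(\bar V)p_\beta(V)$, plus terms of the same charge with fewer factors. So the $\tau_\Phi$ of charge $j$ span all products $p_\alpha(\bar V)p_\beta(V)$ with $|\beta|-|\alpha|=j$.

For $j=0$ these form a unital algebra. It separates partitions, because the functions $p_k(V)p_1(\bar V)^k$ determine the monomials of $V_\nu$ up to a common factor, and hence determine $\nu$. So it contains all functions. For other $j$, multiply by a power of $p_1(V)$ or $p_1(\bar V)$, which vanish nowhere.
\end{proof}

\subsubsection{}
Suppose that $\fu_\nu\ne\fu^\circ_\nu$ for some $\nu$ of size $n$, and let $x^s$ be the lowest power of $x$ at which such a difference occurs. Then $s\ge1$. Let $\mathbf b(\Phi)$ be the vector of coefficients of $x^s$ in $\Phi(\fu_\nu-\fu_\nu^\circ)$. Define $\mathbf t'$ and $\mathbf b'$ in the same way for $\tilde\fu$. Regard $\se_m$ and $\sd$ as diagonal matrices.

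The coefficient of $x^s$ in Lemma \ref{l_one} gives
\[
\mathbf b(\Phi)^t\,\se_m\,\mathbf t'(\Phi')+y^{ms}\,\mathbf t(\Phi)^t\,\se_m\,\mathbf b'(\Phi')=0 .
\]
For any $j$ we can choose $j'$ to satisfy the hypothesis of that lemma. So, by Lemma \ref{l_span}, $\mathbf t(\Phi)=0$ implies $\mathbf b(\Phi)=0$. Hence $\mathbf b(\Phi)=B_j\,\mathbf t(\Phi)$ for a square matrix $B_j$ that depends only on the charge. Similarly $\mathbf b'(\Phi')=B'_{j'}\,\mathbf t'(\Phi')$. Using Lemma \ref{l_span} again, we get
\begin{equation}\label{B}
B_j^t\,\se_m+y^{ms}\,\se_m\,B'_{j'}=0\qquad\text{whenever}\qquad |j+j'+n(m-1)|<n .
\end{equation}

Let $n\ge2$. Then $j+j'+n(m-1)$ may be $0$ or $1$ in \eqref{B}, so $B_j=B$ and $B'_{j'}=B'$ do not depend on the charge. Comparing $m=1$ with $m=2$ gives
\[
B'\sd=y^s\,\sd B' .
\]
The entries of $\sd$ are monomials in $u$ and $v$, so no ratio of two of them equals $y^s$. Therefore $B'=0$, and then $B=0$.

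Let $n=1$. Taking $j'=0$ and $m=1-j$ in \eqref{B} gives $B_j=y^{-js}B_0$. The scalar $B_0$ is the coefficient of $x^s$ in $\langle1|U_\square-U_\square^\circ|1\rangle$, which is zero by Section \ref{s_box}.

In both cases $\mathbf b=0$, contrary to the choice of $s$. This completes the induction and the proof of Theorem \ref{t1}. \qed

\section{Applications}\label{s_app}

\subsection{One exponential is not enough}\label{s_nogo}

Regard the third leg as a symmetric function in a third alphabet $p''$.

\begin{prop}
No invertible degree-preserving operators on the three legs turn the vertex into the plethystic exponential of a polynomial of degree at most one in each of $p_1,p'_1,p''_1$.
\end{prop}

\begin{proof}
Suppose that such operators exist, and normalize them to fix $1$. By \eqref{2leg} and Lemma \ref{l_gauss}, on the first two legs they agree with the gauge of Theorem \ref{t1}, up to a rescaling of the power sums. The kernel of \eqref{main} for $\nu=\square$, divided by the kernel for $\nu=\es$, would then have degree at most one in $p$. But at $p'=0$ this ratio is a nonzero multiple of
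\[
\Big\langle\Exp\Big(\frac{c\,\bar\eta}{1-v}\,\bar V_\pi\,p_1\Big)\Big\rangle,
\]
which by \eqref{moments} has a nonzero component in every degree.
\end{proof}

\subsection{Three legs from two}

Fix $\nu$ of size $n$. For a symmetric Laurent polynomial $\tau$ in $n$ variables, put
\[
\mathcal V^\tau_\nu(x)=\sum_\pi x^{|\pi|}M_\pi\,\tau(V_\pi).
\]
Theorem \ref{t1} says that $\Phi(\fu_\nu(x))=\mathcal V_\nu^{\tau_\Phi}(x)$, with $\tau_\Phi$ as in \eqref{tau}. Since $\det V_\pi=y^{-|\pi|}\sd_\nu$,
\[
\mathcal V^\tau_\nu(x)=\sd_\nu^{-k}\,\mathcal V_\nu^{\tau\cdot\det^k}(xy^k).
\]
For $\Phi=(f,g)$ and $k=\deg f$, the function $\tau_\Phi\cdot\det^k$ is a polynomial in $V$. It therefore has the form $\tau_{(1,g')}$ for an explicit $g'\in\Lambda$, and such matrix elements involve only two legs. The ratio $\Omega_\nu(x)/\Omega_\nu(xy^k)$ is a finite product.

Thus, in the gauge of Theorem \ref{t1}, every 3-leg vertex is a finite linear combination, with explicit rational coefficients, of 2-leg vertices evaluated at $(xy^k,y,zy^{-k})$.

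\subsection{The vertex of $A_{r-1}\times\C$}

Now let $r\ge1$ be arbitrary and let $1\le k\le r$. Let $A_{r-1}$ be the minimal resolution of $\C^2/\Z_r$. The PT vertex of $A_{r-1}\times\C$, with legs $\vec\nu=(\nu_1,\dots,\nu_r)$ along $\C$, is
\[
\mathsf V_{\vec\nu}=\langle1|\,W_{\nu_1}(x_1)\,Q_1^L\,W_{\nu_2}(x_2)\cdots Q_{r-1}^L\,W_{\nu_r}(x_r)\,|1\rangle,\qquad x_k=xw^{1-k}.
\]
In the notation of Section \ref{s_wick}, the vertex function of $\mathcal M(r,n)$ at the fixed point $\vec\nu$ is
\[
\mathcal V_{\vec\nu}(\zeta)=\sum_{\vec\pi}\zeta^{|\vec\pi|}\Big\{\frac{\cT(V_{\vec\nu})-\cT(V_{\vec\pi})}{1-y}\Big\},\qquad V_{\vec\pi}=\sum_ka_kV_{\pi_k}.
\]
Let $E^0_{kl}$ be the value of $E_{kl}$ at $\vec\pi=0$, and put $Q_k=a_k/a_{k+1}$.

\begin{thm}
As power series in $x$ and the $Q_k$,
\[
\frac{\mathsf V_{\vec\nu}}{\mathsf V_{\vec\es}}=\prod_k\Omega_{\nu_k}(x_k)\cdot\Exp\Big(c\sum_{k<l}Q_{kl}E^0_{kl}\Big)\cdot\mathcal V_{\vec\nu}\big((-1)^rxw^{-r/2}\big).
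\]
\end{thm}

\begin{proof}
Substitute \eqref{main} for each factor. The operators $\Psi$ cancel, and \eqref{wick} gives $\mathsf V_{\vec\es}=\fv$ and
\[
\frac{\mathsf V_{\vec\nu}}{\mathsf V_{\vec\es}}=\sum_{\vec\pi}\prod_k\Omega_{\nu_k}(x_k)\,x_k^{|\pi_k|}M_{\pi_k}\cdot\Exp\Big(c\sum_{k<l}Q_{kl}E_{kl}\Big).
\]
The Laurent polynomial $(E_{kl}-E^0_{kl})/(1-y)$ has rank $|\pi_k|-|\pi_l|$. So, by \eqref{bal} with $uvy=1/w$ in place of $\kappa^2$, the coefficient of $\zeta^{|\vec\pi|}$ attached to $\vec\pi$ in $\mathcal V_{\vec\nu}$ is
\[
\prod_k(-w^{1/2})^{(r+2-2k)|\pi_k|}M_{\pi_k}\cdot\Exp\Big(c\sum_{k<l}Q_{kl}(E_{kl}-E^0_{kl})\Big).
\]
For $\zeta=(-1)^rxw^{-r/2}$ we have $\zeta\,(-w^{1/2})^{r+2-2k}=x_k$, and the two sums agree term by term.
\end{proof}

The K\"ahler variables of the surface have become framing weights, the box-counting variable has become a weight of the plane, and the equivariant variable $x$ now counts the degree of quasimaps. The case $r=1$ is the theorem of \cite{Wu}.

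\begin{thebibliography}{99}

\bibitem{Arb} N.~Arbesfeld, \emph{K-theoretic Donaldson--Thomas theory and the Hilbert scheme of points on a surface}, arXiv:1905.04567.

\bibitem{AS} J.~Ayers, A.~Smirnov, \emph{Capped vertex functions for $\Hilb^n(\C^2)$}, arXiv:2406.00498.

\bibitem{CKM} I.~Ciocan-Fontanine, B.~Kim, D.~Maulik, \emph{Stable quasimaps to GIT quotients}, arXiv:1106.3724.

\bibitem{FW} O.~Foda, J.-F.~Wu, \emph{A Macdonald refined topological vertex}, arXiv:1701.08541.

\bibitem{HS} D.~Holmes, Y.~Schuler, \emph{Experiments with membranes, maps and sheaves}, arXiv:2609.03152.

\bibitem{IKV} A.~Iqbal, C.~Koz\c{c}az, C.~Vafa, \emph{The refined topological vertex}, arXiv:hep-th/0701156.

\bibitem{KN} T.~Kimura, G.~Noshita, \emph{Gauge origami and quiver W-algebras IV: Pandharipande--Thomas $qq$-characters}, arXiv:2508.12125.

\bibitem{KOO} Ya.~Kononov, A.~Okounkov, A.~Osinenko, \emph{The 2-leg vertex in K-theoretic DT theory}, arXiv:1905.01523.

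\bibitem{KLT} N.~Kuhn, H.~Liu, F.~Thimm, \emph{The 3-fold K-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.

\bibitem{Liu} H.~Liu, \emph{Quasimaps and stable pairs}, arXiv:2006.14695.

\bibitem{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov, R.~Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory, I}, arXiv:math/0312059.

\bibitem{NO} N.~Nekrasov, A.~Okounkov, \emph{Membranes and sheaves}, arXiv:1404.2323.

\bibitem{Ok} A.~Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem{ORV} A.~Okounkov, N.~Reshetikhin, C.~Vafa, \emph{Quantum Calabi--Yau and classical crystals}, arXiv:hep-th/0309208.

\bibitem{PT} R.~Pandharipande, R.~P.~Thomas, \emph{The 3-fold vertex via stable pairs}, arXiv:0709.3823.

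\bibitem{Sm} A.~Smirnov, \emph{Rationality of capped descendent vertex in K-theory}, arXiv:1612.01048.

\bibitem{Wu} B.~J.~Wuebben, \emph{Circle exchange for stable pairs on balanced local curves}, arXiv:2612.13019.

\end{thebibliography}
\end{document}
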